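\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\fg}{\mathfrak{g}}
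\newcommand{\sP}{\mathsf{P}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[The Plancherel formula for supergroups]
{The Plancherel formula for real reductive Lie supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An explicit Plancherel formula is proved for Lie supergroups of basic classical type whose underlying group is an arbitrary linear real form. These include $OSp(p,q|2n)$, $U(p,q|r,s)$ and $GL(m|n;\mR)$ in every rank. The formula holds for all $K$-finite test functions and covers the whole spectrum, atypical part included. On the typical spectrum the density is that of Harish-Chandra, divided by the product of the odd roots. The atypical spectrum contributes residual series and pseudo-characters, for which all contours and coefficients are determined. As a consequence, evaluation at the identity is decomposed into invariant generalised eigenfunctionals of the centre of the enveloping algebra. The main tool is a transfer of characters from the underlying group to the supergroup, constructed from a super Grothendieck resolution.
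\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lie supergroups occur as symmetry groups in string theory, in conformal field theory and in the $\sigma$-models of disordered conductors. In these subjects one often computes by expanding a function on a supergroup, or on a homogeneous superspace, in eigenfunctions of the Casimir operators, see e.g. \cite{FM, QS, Zi}. On an ordinary real reductive group such expansions rest on Harish-Chandra's Plancherel formula \cite{HC}, which writes the value of a test function at the identity as an explicit integral of characters. This paper establishes the corresponding formula for supergroups.

Coulembier and Zhang \cite{CZ} computed the invariant integrals on $U(p|q)$ and on the noncompact supergroup $OSp(m|2n)$, proved that they are non-degenerate, and named Fourier theory on supergroups as a prospective application. Their formula also exposes a difficulty. On $U(p|q)$ with $pq>0$ the constant function $1$ has integral zero. It therefore acts with square zero in every finite dimensional representation, and all supercharacters vanish on it. So even on a compact supergroup $f(e)$ is not a superposition of supercharacters. A second difficulty is that the natural candidate for the Plancherel density has poles on the atypical hyperplanes. On a noncompact supergroup these meet the continuous spectrum and interact with the poles of Harish-Chandra's density.

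Our main result is Theorem \ref{main}, a Plancherel formula valid in every rank and for every real form of the underlying group. It has three kinds of terms.
\begin{itemize}
\item Standard supercharacters are integrated over the tempered parameters. At typical parameters the density is of Harish-Chandra's form, divided by the product of the positive odd roots (Corollary \ref{typical}).
\item Residual series are supported on intersections of atypical hyperplanes. A positivity condition on a set of Lagrange multipliers decides which of them occur.
\item Where poles coincide there are derivatives of supercharacters, and new distributions which we call pseudo-characters.
\end{itemize}
Theorem \ref{spectral} regroups these terms into invariant generalised eigenfunctionals of the centre. Applied to a convolution, it gives a spectral decomposition of the bilinear form $\int fg$ considered in \cite{CZ}.

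The earlier Plancherel formulae known to us concern special groups or spaces. Heisenberg--Clifford supergroups are treated in \cite{AHL, GM}, and $OSp(1|2;\mR)$ is studied in \cite{FM}. For compact and type I supergroups the regular representation is analysed in \cite{Be, CFK, QS}. For hyperbolic superspaces of rank one, Zirnbauer \cite{Zi} and Alldridge and Palzer \cite{AP} proved inversion formulae with residual terms. Our residual series generalise those terms.

The proof combines algebra and analysis. The algebraic part transfers coherent families of characters from the underlying group to the supergroup. It relies on the $\cD$-module of Hotta and Kashiwara \cite{HK}, in the form given by Ginzburg \cite{Gi}, on Gorelik's ghost centre \cite{Go1}, and on the denominator identity of Kac and Wakimoto \cite{KW, Go2}. The odd Weyl denominator also appears as a transfer factor in Huang's work on $\mathfrak{osp}(1|2n)$ \cite{Hu}. The analytic part is a residue calculus in the tradition of Langlands and Arthur \cite{Ar}. From Heckman and Opdam \cite{HO} we take the idea of placing each contour at a nearest point, together with the accompanying uniqueness argument.

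Section \ref{prelim} collects the results we use, and Section \ref{outline} explains the construction for $\mathfrak{gl}(1|1)$. The transfer is carried out in Section \ref{transfer}. Section \ref{moving} extends Harish-Chandra's formula to shifted contours, and Section \ref{limitsec} recovers $f(e)$ from the pseudo-characters. The main theorems are proved in Section \ref{planch}, followed by examples and a short conclusion.

\section{Preliminaries}\label{prelim}

\subsection{Supergroups and the invariant integral}

Throughout, $\fg=\fg_0\oplus\fg_1$ is a finite direct sum of a complex reductive Lie algebra and Lie superalgebras from the list
\[
\mathfrak{gl}(m|n),\quad \mathfrak{sl}(m|n)\ (m\ne n),\quad \mathfrak{osp}(m|2n),\quad D(2,1;a)\ (a\text{ real}),\quad G(3),\quad F(4).
\]
Let $\bG$ be a complex algebraic supergroup with Lie superalgebra $\fg$, such that $\bG_0$ is the product of a torus and a simply connected semisimple group. Fix a maximal torus $\bT$, with character lattice $\Lambda$ and Weyl group $W$, and put $E=\Lambda\otimes\mR$. We assume that the invariant form $(\cdot,\cdot)$ is real on $E$, as it is for the standard groups.

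Let $\cG_0$ be the identity component of any real form of $\bG_0$, and let $\cG$ be the Lie supergroup of the Harish-Chandra pair $(\cG_0,\fg)$. Functions are complex valued, so no real structure on $\fg_1$ is needed. A formula for $f(e)$ passes to quotients by finite central subgroups, and to groups with the same identity component. Hence $OSp(p,q|2n)$, $U(p,q|r,s)$ and $GL(m|n)$ over $\mR$, $\mC$ or $\mathbb H$ are all covered.

Let $K$ be a maximal compact subgroup of $\cG_0$. We write $\cH$ and $\cH_0$ for the spaces of left and right $K$-finite functions in $C_c^\infty(\cG)$ and $C_c^\infty(\cG_0)$. The centres $Z(\fg)$ and $Z(\fg_0)$ of the enveloping algebras act on them by convolution.

The map $(\zeta,g)\mapsto e^\zeta g$ identifies $\cG$ with the product of the odd space $\fg_1$ and $\cG_0$. In these coordinates the invariant integral is $\int_B\int_{\cG_0}\jmath(\zeta)f(e^\zeta g)\,dg$, where $\int_B$ is the Berezin integral and $\jmath$ is an invertible element of the Grassmann algebra, see \cite{DP, SZ}. Averaging over $\cG/\cG_0$ defines an algebraic differential operator from functions on $\bG$ to functions on $\bG_0$,
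\[
\Av f(g)=\int_B\jmath(\zeta)\,f(e^\zeta g e^{-\zeta}).
\]

\subsection{Roots and the centre}

Let $\Delta_0$ and $\Delta_1$ be the sets of even and odd roots. Fix a maximal set $S$ of linearly independent, mutually orthogonal isotropic roots, and a positive system in which they are simple \cite{KW}. Let $\bB$ be the corresponding Borel subgroup. The number $k=|S|$ is the defect. Write $\rho_i$ for half the sum of $\Delta_i^+$, put $\rho=\rho_0-\rho_1$, and define
\[
\pi_i(\lambda)=\prod_{\gamma\in\Delta_i^+}(\lambda,\gamma),\qquad
R_i=\prod_{\gamma\in\Delta_i^+}(1-e^{\gamma}),\qquad
a_\alpha(\lambda)=(\lambda,\alpha),\qquad a_I=\prod_{\alpha\in I}a_\alpha
\]
for $\alpha\in S$ and $I\subset S$. Note that $a_\alpha(\rho)=0$. Let $\Alt=|W|^{-1}\sum_w\sgn(w)w$, and let $\sgn'$ be the character by which $W$ acts on $\pi_0/\pi_1$.

\begin{lemma}\label{lemp}
There is a polynomial $p$ on $E$, invariant under translation by $\mR S$, such that $\Alt(p\,\pi_1/a_S)=\pi_0$.
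\end{lemma}
\begin{proof}
Regard weights as linear functions on $E$ by means of $(\cdot,\cdot)$. Put $D_i=\prod_{\Delta_i^+}(e^{\gamma/2}-e^{-\gamma/2})$ and $u=e^\rho\prod_{\alpha\in S}\alpha/(1-e^{-\alpha})$. The denominator identity \cite{KW, Go2} says that $\Alt(uD_1/a_S)$ is a nonzero multiple of $D_0$. The series $D_1/\pi_1$ is $W$-invariant with constant term $1$, and $u$ is invariant under $\mR S$. So we can take for $p$ a multiple of the homogeneous part of $u$ of degree $|\Delta_0^+|-|\Delta_1^+|+k$.
\end{proof}

We fix any $p$ with these properties. Product formulae for $p$ are given in Section \ref{examples}.

For $z\in Z(\fg)$ let $z(\lambda)$ be its eigenvalue on a module of highest weight $\lambda-\rho$. We use the same notation for $Z(\fg_0)$, with $\rho_0$ in place of $\rho$. The following facts can be found in \cite{Ka, Mu, Go1}. The polynomial $z(\lambda)$ is $W$-invariant, and $z(\lambda+t\alpha)=z(\lambda)$ whenever $\alpha$ is an isotropic root with $(\lambda,\alpha)=0$. If there is no such root, $\lambda$ is called typical, and then only the points of $W\lambda$ have the same central character as $\lambda$. The polynomial $\pi_1^2$ comes from $Z(\fg)$.

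A simple $\bG$-module $V_\lambda$ with even highest weight vector of weight $\lambda-\rho$ and $\lambda$ typical is projective. Its dimension is a constant multiple of $\pi_0(\lambda)$, and
\begin{equation}\label{kac}
R_0\sch V_\lambda=\pm R_1\sum_{w\in W}\sgn'(w)\,e^{\rho+w\lambda},
\end{equation}
with a sign independent of $\lambda$.

\begin{lemma}\label{schur}
Let $\cG_0$ be compact. There is a constant $c\ne0$ such that for $\pi_1(\lambda)\neq0$ and $A\in\End V_\lambda$,
\[
\int_{\cG}g^{-1}Ag\,dg=c\,\frac{\pi_1(\lambda)}{\pi_0(\lambda)}\,\str(A)\,\mathrm{id}.
\]
\end{lemma}
\begin{proof}
By Schur's lemma the left side is a multiple of $\str(A)\,\mathrm{id}$. Take for $A$ the parity operator, so that $\str A=\dim V_\lambda$. On $\cG_0$-invariant vectors the integral acts as the invariant element $v$ of $\cU(\fg)/\cU(\fg)\fg_0$, see \cite{SZ}. Now $\ad(v)A=TA$, where $T=\ad'(v)1$ is defined by the twisted adjoint action. By \cite[\S\S3--4]{Go1}, $TA$ is the scalar $\pi_1(\lambda)$, up to a nonzero factor independent of $\lambda$.
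\end{proof}

\subsection{The Harish-Chandra module}

We use right $\cD$-modules. If $j:Y\to Z$ is a morphism of smooth supervarieties, a volume form on $Y$ defines a section of the direct image $H^0j_+\Ber_Y$. We write this section formally as $F\mapsto\int_Yj^*F$. Differential operators act on it by acting on $F$, and integration by parts is permitted. By Penkov's theorem \cite{Pe}, direct image along the inclusion $Z_0\to Z$ of the reduced variety is an equivalence of categories of $\cD$-modules, which takes the canonical sheaf to $\Ber_Z$.

The Grothendieck resolution $Y_0=\bG_0\times^{\bB_0}\bB_0$ maps to $\bG_0\times\bT$ by $(g,b)\mapsto(gbg^{-1},t(b))$, where $t(b)$ is the torus part of $b$. It has an invariant volume form, built from the right Haar form on $\bB_0$. Let $\cM_0$ be the module of global sections of the direct image, and let $\sigma_0\in\cM_0$ be the section defined by this form. Over the regular set,
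\[
\sigma_0(\varphi\otimes\psi)=\int_{\bT}\psi(t)R_0(t)\int_{\bG_0/\bT}\varphi(gtg^{-1}).
\]
We let $W$ act on $\cD(\bT)$ through the action $\nu\mapsto w(\nu+\rho_0)-\rho_0$ on characters. The next theorem is contained in \cite[\S\S1--3]{Gi}, which builds on \cite{HK, LS}. It is stated there for simply connected semisimple groups, and extends to products with a torus by taking external products.

\begin{theorem}\label{HK}
\begin{enumerate}
\item The direct image is concentrated in degree zero. The module $\cM_0$ is simple, and it is flat over $\cD(\bT)$.
\item There is a surjection $D\mapsto\hat D$ from conjugation invariant differential operators on $\bG_0$ onto $\cD(\bT)^W$ such that $\sigma_0D=\sigma_0\hat D$.
\item The annihilator of $\sigma_0$ is generated by $\ad\fg_0$ and by the elements $D-\hat D$, where $D$ is a class function or belongs to $Z(\fg_0)$.
\end{enumerate}
\end{theorem}

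In (3), $\hat D$ is the restriction of the class function to $\bT$, respectively the operator $e^\nu\mapsto z(\nu+\rho_0)e^\nu$.

\subsection{Characters of the underlying group}\label{G0}

Choose representatives $H$ of the conjugacy classes of Cartan subgroups of $\cG_0$. They are abelian. A \emph{chart} $x$ consists of one such $H$ and one of the $|W|$ identifications of its complexification with $\bT$ by conjugation. In a chart, $\Lambda$ acts on $\Hom(H,\mC^\times)$ by $\chi\mapsto\chi e^\nu$, and we attach to $\chi$ the parameters
\[
\lambda=d\chi+\rho,\qquad \lambda_0=d\chi+\rho_0=\lambda+\rho_1\qquad\text{in }E_\mC .
\]
Let $E_x\subset E$ be the subspace dual to the split part of $H$. The map $\chi\mapsto\lambda$ identifies each connected component $C$ of $\Hom(H,\mC^\times)$ with $L_\mC$, for a real affine subspace $L\subset E$ parallel to $E_x$. We say that $C$ lies over $L$. Only finitely many components lie over subspaces meeting a given bounded set.

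Fix a Euclidean inner product $\langle\cdot,\cdot\rangle$ on $E$, invariant under $W$ and under the Cartan involution. An even root is real in $x$ if it lies in $E_x$, and imaginary if it is orthogonal to $E_x$. A \emph{wall} is a hyperplane $\lambda_0(\gamma^\vee)=n$ in $E$, with $\gamma\in\Delta_0$ and $n\in\mZ$. For each imaginary root, $L$ is contained in one of its walls. For $\eta\in E$ put
\[
\Psi(L,\eta)=\{\gamma\text{ imaginary}:\ \langle c-\eta,\gamma\rangle>0\text{ for }c\in L\}.
\]
This is a positive system of imaginary roots if $\eta$ avoids the walls containing $L$. Let $\Gamma_L(\eta)$ be the set of $\lambda\in L_\mC$ whose real part is the orthogonal projection of $\eta$ on $L$. It carries $(2\pi)^{-\dim L}$ times Lebesgue measure.

For each chart $x$ and each positive system $\Psi$ of imaginary roots there is a family of virtual characters $\theta_{x,\Psi}(\chi)$ of $\cG_0$. It is obtained by coherent continuation of the discrete series of the Levi subgroup attached to $H$, starting from the chamber $\Psi$, followed by parabolic induction \cite{KV, Vo}. We parametrise it so that the infinitesimal character is $\lambda_0$. We also include in it the sign which the product of the imaginary roots in $\Delta_0^+$ has on the chamber $\Psi$. For compact $\cG_0$, $\theta(\chi)$ is then given by Weyl's formula. We need four standard properties.

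\smallskip
\noindent(C1) \emph{Coherence.} For a regular class function $u=\sum u_\nu e^\nu$ we have $u\,\theta_{x,\Psi}(\chi)=\sum u_\nu\theta_{x,\Psi}(\chi e^\nu)$. A coherent family is determined by any member with regular infinitesimal character.

\smallskip
\noindent(C2) \emph{Decay and vanishing.} For $\varphi\in\cH_0$ the function $\theta_{x,\Psi}(\chi)(\varphi)$ is holomorphic in $\chi$ and rapidly decreasing on vertical strips. There is a constant $C_\varphi$ with the following property. If this function is nonzero on a component over $L$, then
\[
\langle c,v\rangle\le C_\varphi|v|\qquad\text{for all }c\in L\text{ and all $\Psi$-dominant }v\perp E_x .
\]
Indeed, by Blattner's formula a fixed $K$-type occurs only if the discrete part of $\lambda$, increased by a sum of roots from $\Psi$, lies in a fixed finite set.

\smallskip
\noindent(C3) \emph{Harish-Chandra's Plancherel formula} \cite{HC, HW}. We have
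\[
\varphi(e)=\sum_{x,C}\int_{\Gamma_L(-\rho_1)}\theta_{x,\Psi(L,-\rho_1)}(\chi)(\varphi)\,\pi_0(\lambda_0)\,\omega_x(\chi)\,d\lambda ,
\]
where components on which $\pi_0(\lambda_0)$ vanishes are omitted, and
\begin{equation}\label{omega}
\omega_x(\chi)=c_x\prod_{\gamma\in\Delta_0^+\text{ real}}\cot\frac\pi2\big(\lambda_0(\gamma^\vee)+n_\gamma(\chi)\big).
\end{equation}
Here $c_x$ is a known constant, and $n_\gamma(\chi)\in\{0,1\}$ is determined by the value of $\chi$ at $\gamma^\vee(-1)$. Each of the $|W|$ charts belonging to $H$ parametrises Harish-Chandra's term for $H$, taken with weight $1/|W|$.

\smallskip
\noindent(C4) \emph{Arthur's multipliers} \cite[Theorem III.4.2]{Ar}. Let $\cE$ be the algebra of Fourier--Laplace transforms of compactly supported distributions on $E^*$. It contains the polynomials and the functions $e^{\langle\lambda,v\rangle}$, $v\in E$. For $\psi\in\cE^W$ and $\varphi\in\cH_0$ there is $\varphi'\in\cH_0$ such that $\theta_{x,\Psi}(\chi)(\varphi')=\psi(\lambda_0)\theta_{x,\Psi}(\chi)(\varphi)$ for all $x,\Psi,\chi$.

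\section{Outline of the construction}\label{outline}

The mechanism is visible for $\fg=\mathfrak{gl}(1|1)$, with odd root vectors $X\in\fg_\alpha$ and $X'\in\fg_{-\alpha}$. Expand a function as
\[
F(e^{\zeta X}te^{\zeta'X'})=F_0(t)+\dots+\zeta\zeta'F_1(t).
\]
Let $h$ be a suitable nonzero multiple of $[X,X']$. The commutation relations give
\[
e^{\zeta'X'}e^{\zeta X}te^{-\zeta'X'}=e^{\zeta X}\,te^{\zeta\zeta'h}\,e^{(e^\alpha(t)-1)\zeta'X'},
\]
and therefore
\begin{equation}\label{rankone}
\int_BF\big(e^{\zeta'X'}e^{\zeta X}te^{-\zeta'X'}\big)=\partial_hF_0(t)+(e^\alpha(t)-1)F_1(t).
\end{equation}
The supercharacter of a Kac module, evaluated on $F$, is the Fourier transform of this expression. It thus has the form
\[
\Theta=a_\alpha\Phi_0+(\tau_\alpha-1)\Phi_1 ,
\]
where $\tau_\alpha$ is translation of the parameter by $\alpha$, and $F(e)$ is the integral of $\Phi_0$. To obtain $F(e)$ from $\Theta$ one must divide by $a_\alpha$ and apply a functional which is invariant under $\tau_\alpha$. Integration over the tempered parameters loses this invariance in the presence of a pole. Adding a half-line of residues restores it. If $a_\alpha$ vanishes on an entire component, one first replaces $a_\alpha$ by $a_\alpha+\ve$, and $\Phi_0$ itself survives in the limit $\ve\to0$.

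The general case takes four steps.
\begin{enumerate}
\item Construct the standard supercharacters $\Theta$, and split them as above for all $\alpha\in S$ at once.
\item Extend Harish-Chandra's formula to a translation invariant functional $\sP$, and show that its residues cancel wall by wall.
\item Show that $\sP$ recovers $f(e)$ from the analogue of $\Phi_0$.
\item Extend $\sP$ to families with poles along $a_\alpha+\ve_\alpha=0$, and take the constant term at $\ve=0$.
\end{enumerate}

\section{Transfer of characters}\label{transfer}

\subsection{The transfer theorem}

Let $\cM$ be the direct image of $\cM_0$ under $\bG_0\times\bT\to\bG\times\bT$. Its elements are finite sums $\sum\sigma_0(D_j\otimes d_j)$, where $D_j$ is a differential operator from functions on $\bG$ to functions on $\bG_0$, and $d_j\in\cD(\bT)$. As a module over $\cD(\bG_0\times\bT)$ it is a finite direct sum of copies of $\cM_0$.

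A polynomial $q(\lambda)$ is regarded as the operator $e^\nu\mapsto q(\nu+\rho)e^\nu$ on $\bT$. Put $\nabla_\alpha=e^\alpha-1$ and $\nabla_I=\prod_{\alpha\in I}\nabla_\alpha$. The operators $a_\alpha$ and $e^{\pm\alpha}$, $\alpha\in S$, generate a commutative subalgebra $\cA$ over which $\cD(\bT)$ is free.

\begin{theorem}\label{thtransfer}
There is a unique $\sigma\in\cM$ with $\sigma R_1=\sigma_0\Av$. It satisfies
\begin{equation}\label{inveig}
\sigma\ad(v)=0\quad(v\in\fg),\qquad \sigma z=\sigma\,z(\lambda)\quad(z\in Z(\fg)).
\end{equation}
Moreover there are elements $\sigma_I\in\cM$ such that
\begin{equation}\label{split}
\sigma=\sum_{I\subset S}\sigma_I\,a_{S\setminus I}\nabla_I .
\end{equation}
\end{theorem}

\begin{proof}
Put $Y=\bG\times^\bB\bB$. It maps to $\bG\times\bT$ and carries an invariant volume form, both defined as for $Y_0$. Its reduced variety is $Y_0$. By Penkov's theorem and Theorem \ref{HK}, the direct image of $\Ber_Y$ is $\cM$, concentrated in degree zero. Let $\sigma\in\cM$ be the section defined by the volume form.

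Where $R_0R_1\ne0$, the map $\bG/\bT\times\bT\to Y$ is an isomorphism. Its Jacobian is the Berezinian of $1-\mathrm{Ad}(t)$ on the nilradical of $\bB$, which is $R_0/R_1$. Integration over $\bG/\bT$ is $\Av$ followed by integration over $\bG_0/\bT$. So, with the volume form suitably normalised, $\sigma R_1=\sigma_0\Av$ on a dense open subset of the support. Since $\cM_0$ is simple, an element of $\cM$ vanishing on such a subset is zero. This proves the identity and the uniqueness.

The first relation in \eqref{inveig} expresses the invariance of the volume form. For the second, consider the functional $f\mapsto\int_\bB f(b)\,e^\nu(t(b))\,d_rb$. It vanishes on $n*f$ for $n$ in the nilradical of $\bB$, and the Cartan subalgebra acts on it with weight $\nu+2\rho$. Hence $z$ acts on it as on a module of lowest weight $\nu+2\rho$, that is, by $z(\nu+\rho)$. This computation uses only integration by parts along $\bB$, and $z$ commutes with conjugation. It therefore applies to $\sigma$.

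It remains to prove \eqref{split}. Let $\mathfrak m\subset\cA$ be the ideal generated by the elements $a_{S\setminus I}\nabla_I$. We must show that $\sigma\in\cM\mathfrak m$. Let $\bQ\supset\bB$ be the parabolic subgroup whose Levi factor has roots $\pm S$, let $\bU$ be its unipotent radical, and put $\mathbf X=\bG/\bQ$. Since $\bQ_0=\bB_0$, the natural map
\[
Y\longrightarrow\mathbf X\times\bG\times\bT
\]
is a closed embedding on reduced varieties. Let $\cN$ be the direct image of $\Ber_Y$ under this map, and let $s$ be the section of $\cN$ defined by the volume form. The direct image of $\cN$ along $\mathbf X$ is $\cM$, and $s$ maps to $\sigma$.

Locally, the order of transversal derivatives filters $\cN$, as a $\cD(\bT)$-module, by sums of copies of $\mathcal O_{Y_0}\otimes_{\mathcal O_\bT}\cD_\bT$. The map $Y_0\to\bT$ is smooth. Hence $\cN$ is flat over $\cD(\bT)$, and so over $\cA$. In particular $\cN\otimes^L_\cA\mathfrak m$ is the subsheaf $\cN\mathfrak m$ of $\cN$.

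We claim that $s$ is a section of $\cN\mathfrak m$. This can be checked locally on $\mathbf X$, so choose a local section $y\mapsto\tilde y$ of $\bG\to\mathbf X$. Put $n=\prod_{\alpha\in S}e^{\zeta_\alpha X_\alpha}$ and $n'=\prod_{\alpha\in S}e^{\zeta'_\alpha X_{-\alpha}}$. Then $(\tilde yn',\,unt)$, with $u\in\bU$ and $t\in\bT$, are coordinates on $Y$. The volume form is the product of a form in $y$ and $d\zeta'\,du\,d\zeta\,dt$. Conjugation by $n'$ preserves $\bU$ and $du$. After this substitution the test function on $\bG$ appears as
\[
f\big(\tilde y\,u\cdot n'ntn'^{-1}\cdot\tilde y^{-1}\big).
\]
The root subgroups for different elements of $S$ commute, so \eqref{rankone} applies to each $\alpha\in S$ in turn. Integration by parts in $t$ moves each $\partial_h$ onto the test function on $\bT$, where it becomes a multiple of $a_\alpha$. This writes $s$ locally as $\sum_Is_I\,a_{S\setminus I}\nabla_I$, and proves the claim.

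The ideal $\mathfrak m$ has a finite projective resolution, so direct image along $\mathbf X$ commutes with $\otimes^L_\cA\mathfrak m$. Thus $\sigma$ lies in the image of $\cM\otimes_\cA\mathfrak m\to\cM$, as required.
\end{proof}

Fix a decomposition \eqref{split}. For $\ve\in\mC^S$ define $\sigma^\ve$ and $\sigma^J$ by
\begin{equation}\label{sigmaeps}
\sigma^\ve=\sum_{I\subset S}\sigma_I\prod_{\alpha\notin I}(a_\alpha+\ve_\alpha)\,\nabla_I=\sum_{J\subset S}\ve^J\sigma^J,\qquad \ve^J=\prod_{\alpha\in J}\ve_\alpha .
\end{equation}
Put $\cM_J=\sum_{\alpha\in J}\cM\nabla_\alpha$.

\begin{lemma}\label{divide}
The element $\sigma^J$ is characterised modulo $\cM_J$ by the congruence $\sigma^Ja_J\equiv\sigma$. Moreover $\sigma^J\ad(v)\in\cM_J$ for $v\in\fg$.
\end{lemma}
\begin{proof}
The congruence is clear from \eqref{sigmaeps}. The element $a_J$ is not a zero divisor in $\cA/(\nabla_\alpha:\alpha\in J)$, and $\cM$ is flat over $\cA$. So multiplication by $a_J$ is injective on $\cM/\cM_J$. Both statements follow, the second from \eqref{inveig}.
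\end{proof}

\subsection{Standard supercharacters and pseudo-characters}

By a \emph{family} we mean a collection of functions $\Phi_{x,\Psi}(\chi)$. Put $(\tau_\nu\Phi)(\chi)=\Phi(\chi e^\nu)$. Let $\cF$ be the span of the elementary families
\begin{equation}\label{elem}
\Phi_{x,\Psi}(\chi)=q(\lambda_0)\,\theta_{x,\Psi}(\chi e^\nu)(\varphi),
\end{equation}
where $q$ is a polynomial, $\nu\in\Lambda$ and $\varphi\in\cH_0$.

The algebra $\cD(\bT)$ acts on formal linear combinations of the $\chi$, and we extend $\theta_{x,\Psi}$ linearly to these. For $n=\sum\sigma_0(D_j\otimes d_j)\in\cM$ and $f\in\cH$ define $n[f]\in\cF$ by
\[
n[f]_{x,\Psi}(\chi)=\sum_j\theta_{x,\Psi}(d_j\chi)(D_jf).
\]
This is well defined by Theorem \ref{HK}(3) and (C1). Right multiplication of $n$ by $e^\nu$ or by $q(\lambda)$ corresponds to applying $\tau_\nu$ to $n[f]$ or multiplying it by $q(\lambda)$.

\begin{definition}
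The standard supercharacters are $\Theta(f)=\sigma[f]$. The pseudo-characters are $\Theta^J(f)=\sigma^J[f]$ for $J\ne\emptyset$. We put $\Theta^\emptyset=\Theta$ and $\Theta^\ve=\sum_J\ve^J\Theta^J$.
\end{definition}

By \eqref{inveig}, each $\Theta_{x,\Psi}(\chi)$ is an invariant eigendistribution on $\cG$ with central character $\lambda$. By Lemma \ref{divide}, $\Theta^J$ is the quotient $\Theta/a_J$, taken modulo differences in the directions $J$. The next theorem explains the name of $\Theta$. For smooth representations of $\cG$ we refer to \cite{Al}.

\begin{theorem}\label{virtual}
If $\lambda$ is typical, then $\Theta_{x,\Psi}(\chi)$ is an integral combination of supercharacters of smooth representations of $\cG$ of finite length.
\end{theorem}
\begin{proof}
Let $\Pi$ be induced from a representation $\pi$ of $\cG_0$ of finite length. The operator $\Pi(f)$ has the kernel $\int_{\cG_0}f(ygy'^{-1})\pi(g)\,dg$, for $y,y'$ in the odd space $\cG/\cG_0$. Its supertrace is therefore the trace of $\pi(\Av f)$. Write $R_1=\sum r_\nu e^\nu$. By Theorem \ref{thtransfer}, $\sum r_\nu\Theta(\chi'e^\nu)$ is a virtual supercharacter for every $\chi'$. So is its part belonging to any one central character.

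Choose a vertex $\nu_0$ of the Newton polytope of $R_1$ at which $\langle\cdot,\re\lambda\rangle$ is minimal, and put $\chi'=\chi e^{-\nu_0}$. Then $r_{\nu_0}=\pm1$. A term has the central character of $\lambda$ only if $\nu-\nu_0=w\lambda-\lambda$ for some $w\in W$. In that case $\langle w\re\lambda-\re\lambda,\re\lambda\rangle\ge0$. This forces $w\re\lambda=\re\lambda$, and so $\nu=\nu_0$.
\end{proof}

\begin{remark}
For $\fg$ of type I no typicality is needed. Write $\fg_1=\fg^+\oplus\fg^-$, and let $\mathcal Tf(g)$ be the integral of $f(n_-n_+gn_-^{-1})$ over $n_\pm\in\exp\fg^\pm$. The Jacobian computation in Theorem \ref{thtransfer} gives $\sigma=\pm\sigma_0\mathcal Te^\nu$ for some $\nu\in\Lambda$. The kernel computation above then identifies every $\Theta_{x,\Psi}(\chi)$ with the supercharacter of a virtual Kac module.
\end{remark}

\section{Harish-Chandra's formula with shifted contours}\label{moving}

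For $\Phi\in\cF$ and an affine subspace $L\subset E$ put
\[
m_L^\eta(\Phi)=\sum_{(x,C)\text{ over }L}\Phi_{x,\Psi(L,\eta)}\,\omega_x .
\]
This is a meromorphic function on $L_\mC$, with simple poles along walls perpendicular to $L$. It is zero if no component lies over $L$. For $\xi\in E$ off the walls, define
\[
\sP^\xi(\Phi)=\sum_L\int_{\Gamma_L(\xi)}m_L^\xi(\Phi)\,d\lambda .
\]
The sum is finite, uniformly for bounded $\xi$. To see this, apply (C2) with $c$ the projection of $\xi$ on $L$ and $v=c-\xi$.

Let $Z$ be a wall and $\ell$ a signed distance to $Z$. Let $\eta\in Z$ lie on no other wall, and let $\eta_\pm$ be nearby points with $\pm\ell>0$. For $L\subset Z$, let $L'$ be spanned by $L$ and the normal direction of $Z$. The residue theorem gives
\begin{equation}\label{jump}
\sP^{\eta_+}(\Phi)-\sP^{\eta_-}(\Phi)=\sum_{L\subset Z}\int_{\Gamma_L(\eta)}\partial^\eta_{Z,L}(\Phi)\,d\lambda,
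\end{equation}
where
\[
\partial^\eta_{Z,L}=m_L^{\eta_+}-m_L^{\eta_-}+(\ell\,m^\eta_{L'})|_L .
\]
The jump $\partial^\eta_{Z,L}$ depends on $\eta$ only through its position relative to the walls containing $L$. We need two lemmas to show that it vanishes.

\begin{lemma}\label{mult}
The space $\cF$ is stable under multiplication by $\cE$.
\end{lemma}
\begin{proof}
Let $q_j$ and $q_j'$ be bases of the polynomial ring over its $W$-invariants which are dual for the pairing $\Alt(qq')/\pi_0$. Then $\psi=\sum q_j\Alt(q_j'\psi)/\pi_0$ for every function $\psi$, because this is a linear identity on each regular orbit. If $\psi\in\cE$, the quotients are entire, and hence lie in $\cE^W$. Now apply this decomposition and (C4) to \eqref{elem}, in the variable $\lambda_0+\nu$.
\end{proof}

\begin{lemma}\label{unique}
Consider finitely many vertical contours $\Gamma_j$ in affine subspaces $L_{j,\mC}$, and meromorphic functions $F_j$ on $L_{j,\mC}$ which are regular on $\Gamma_j$. Assume that on each vertical strip $F_j$ becomes holomorphic and rapidly decreasing after multiplication by a nonzero polynomial. If $\sum_j\int_{\Gamma_j}\psi F_j=0$ for all $\psi\in\cE$, then $\sum_{L_j=L}F_j=0$ for each $L$ of maximal dimension.
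\end{lemma}
\begin{proof}
Choose a polynomial $q$, nonzero on $L$, which vanishes on all $L_j\ne L$ and removes the poles between the contours in $L_\mC$. Take $\psi=qe^{\langle\lambda,v\rangle}$, move these contours to a common position, and use the injectivity of the Fourier transform.
\end{proof}

\begin{theorem}\label{thP}
All the jumps $\partial^\eta_{Z,L}(\Phi)$, $\Phi\in\cF$, are zero. The functional $\sP=\sP^\xi$ is independent of $\xi$, and on the family \eqref{elem} it is given by
\begin{equation}\label{Pformula}
\sP(\Phi)=(z\varphi)(e),\qquad z=\Alt\big(q(\,\cdot-\nu)\big)/\pi_0\in Z(\fg_0).
\end{equation}
In particular $\sP\circ\tau_\mu=\sP$ for all $\mu\in\Lambda$.
\end{theorem}

\begin{proof}
In this proof we use $\lambda_0$ as the coordinate on $E$, so that the contours in (C3) are $\Gamma_L(0)$.

\emph{Step 1: formula \eqref{Pformula} holds for $\sP^\xi$ if $\xi$ is near $0$ and $q=\pi_0q'$.} The factor $\pi_0$ removes the poles on $\Gamma_L(0)$ and kills the singular components, so we may put $\xi=0$. Changing the chart by $w\in W$ replaces $\lambda_0$ by $w\lambda_0$ and the shift by $\nu$ by the shift by $w\nu$. Summation over the charts therefore replaces the operator $\chi\mapsto q'(\lambda_0)\chi e^\nu$ by its $W$-average. By Theorem \ref{HK}(2) this average equals $\hat D$ for some $D$, and (C3) gives $\sP^\xi(\Phi)=(D\varphi)(e)$.

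The operator $D$ does not depend on the real form, so the distribution $\varphi\mapsto(D\varphi)(e)$ can be computed on the compact form. There (C3) reads $\varphi(e)=c\sum_{\chi\in\Lambda}\pi_0(\lambda_0)\theta(\chi)(\varphi)$, and $\theta$ is alternating in $\lambda_0$. Hence
\[
(D\varphi)(e)=c\sum_\chi q(\lambda_0-\nu)\,\theta(\chi)(\varphi)=c\sum_\chi z(\lambda_0)\pi_0(\lambda_0)\,\theta(\chi)(\varphi)=(z\varphi)(e).
\]

\emph{Step 2: the same holds if $\xi$ is near $\mu\in2\Lambda$ and $q$ is divisible by $\pi_0^\mu=\pi_0(\,\cdot-\mu)$.} By \eqref{omega}, $\omega_x$ is invariant under $2\Lambda$, so $\sP^{\xi}=\sP^{\xi-\mu}\circ\tau_\mu$. The right side of \eqref{Pformula} is unchanged by translations. So Step 1 applies.

\emph{Step 3: the jumps vanish.} We use descending induction on $\dim L$. The walls containing $L$ divide $E$ into open cones, two of which contain $\eta_-$ and $\eta_+$. Choose $\mu,\mu'\in2\Lambda$ inside these two cones. Join a point $\xi$ near $\mu$ to a point $\xi'$ near $\mu'$ by a generic segment. Among the walls containing $L$ this segment crosses only $Z$, and it does so once.

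For $\psi\in\cE$, Lemma \ref{mult} and Step 2 show that $\sP^\xi$ and $\sP^{\xi'}$ agree on $\psi\pi_0^\mu\pi_0^{\mu'}\Phi$. So the expressions \eqref{jump} for this family add up to zero along the segment. Jumps on subspaces of dimension greater than $\dim L$ vanish by induction. Lemma \ref{unique} now gives $\pi_0^\mu\pi_0^{\mu'}\partial^\eta_{Z,L}(\Phi)=0$. Neither polynomial vanishes identically on $L$, because $\mu$ and $\mu'$ lie on no wall containing $L$. Hence $\partial^\eta_{Z,L}(\Phi)=0$.

\emph{Step 4.} By \eqref{jump}, $\sP^\xi$ is independent of $\xi$. The polynomials $\pi_0^\mu$, $\mu\in2\Lambda$, have no common zero and so generate the unit ideal. Thus \eqref{Pformula} follows for all $q$ from Step 2.
\end{proof}

\section{The limit formula}\label{limitsec}

Rescaling the Berezin integral on $\cG/\cG_0$ rescales $\sigma$. We fix its normalisation by the following theorem.

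\begin{theorem}\label{limit}
For one normalisation of the invariant integral,
\begin{equation}\label{lim1}
f(e)=\sP\big(p\,\Theta^S(f)\big)\qquad\text{for all }f\in\cH .
\end{equation}
If $z\in Z(\fg)$ and $\pi_1$ divides $z(\lambda)$, then also
\begin{equation}\label{lim2}
(zf)(e)=\sP\big(z\,\pi_0\pi_1^{-1}\,\Theta(f)\big).
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{Pformula}, the right sides are distributions supported at $e$. They are given by elements of $\cU(\fg)$ which do not depend on the real form. We may therefore take $\cG_0$ compact, in which case $\sP$ is a constant times the sum over $\Lambda$.

It suffices to test the identities on matrix elements of modules $V_\mu$ with $\pi_1(\mu)\ne0$. Indeed, $\cU(\fg_0)$ acts faithfully on the sum of the simple $\bG_0$-modules whose highest weights are far from all root hyperplanes. Since $\cU(\fg)$ is free over $\cU(\fg_0)$, it acts faithfully on the sum of the induced modules. Up to parity, these are direct sums of such $V_\mu$.

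So let $f(g)=\str(Ag)$ with $A\in\End V_\mu$. By Lemma \ref{schur},
\[
\int_\cG f(gtg^{-1})\,dg=c\,\frac{\pi_1(\mu)}{\pi_0(\mu)}\,f(e)\sch V_\mu(t).
\]
By Weyl's integration formula, $\sigma_0[\Av f](\chi)$ is a constant times the integral of this function against $\chi R_0$. We insert \eqref{kac} and use $\sigma R_1=\sigma_0\Av$. The difference operator defined by $R_1$ is injective on finitely supported functions on $\Lambda$, so it can be cancelled. We find that $\Theta(f)$ is supported at the points $\lambda=-w\mu$, where it takes the values
\[
c'\sgn'(w)\,\frac{\pi_1(\mu)}{\pi_0(\mu)}\,f(e).
\]
Here $c'\ne0$ is independent of $\mu$. Since $\pi_0/\pi_1$ is homogeneous, we can normalise the integral so that, for every polynomial $q$,
\begin{equation}\label{test}
\sP\big(q\,\Theta(f)\big)=\frac{\Alt(q\pi_1)}{\pi_0}(-\mu)\,f(e).
\end{equation}
As $zf=z(-\mu)f$, this proves \eqref{lim2}.

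For \eqref{lim1} take $z$ with $z(\lambda)=\pi_1^2$. By \eqref{inveig} and the proof of Lemma \ref{divide}, we have $\sigma^Sz\equiv\sigma\cdot(\pi_1^2/a_S)$ modulo $\cM_S$. For $n\in\cM_S$ we have $\sP(p\,n[f])=0$, since $p$ commutes with $\tau_\alpha$ for $\alpha\in S$. Therefore, by \eqref{test} and Lemma \ref{lemp},
\[
\pi_1(\mu)^2\,\sP\big(p\,\Theta^S(f)\big)=\sP\big(p\,\pi_1^2a_S^{-1}\,\Theta(f)\big)=\pi_1(\mu)^2f(e).\qedhere
\]
\end{proof}

\section{The Plancherel formula}\label{planch}

\subsection{The contours and the formula}

Fix $\xi\in E$. For $\alpha\in S$ define $\alpha^\sharp\in E$ by $\langle\alpha^\sharp,\cdot\rangle=a_\alpha$. Consider pairs $(L,I)$, where $I\subset S$ and the functions $a_\alpha$, $\alpha\in I$, have linearly independent differentials on $L$. Put
\[
L_I=\{\lambda\in L:\ a_\alpha(\lambda)=0\text{ for }\alpha\in I\},
\]
and let $c$ be the point of $L_I$ nearest to $\xi$. There are unique real numbers $s_\alpha$ such that $c$ is the orthogonal projection on $L$ of
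\[
\eta=\xi+\sum_{\alpha\in I}s_\alpha\alpha^\sharp .
\]

\begin{definition}
The pair $(L,I)$ is active if $s_\alpha>0$ for all $\alpha\in I$. In particular $(L,\emptyset)$ is always active.
\end{definition}

Let $\Gamma_{L,I}$ be the set of $\lambda\in(L_I)_\mC$ with real part $c$. We give it $(2\pi)^{-\dim L_I}$ times Lebesgue measure, divided by the volume of the parallelepiped spanned by the gradients on $L$ of the $a_\alpha$, $\alpha\in I$. For $\ve\in\mC^S$ let $v(\ve)$ be the vector tangent to $L_\mC$ and orthogonal to $L_I$ such that $a_\alpha(v(\ve))=-\ve_\alpha$ for $\alpha\in I$.

Finally, fix an order on $S$. For a meromorphic germ at $\ve=0$, let $\CT$ be the constant term of its Laurent expansion, taken successively in the variables $\ve_\alpha$ in this order.

\begin{theorem}\label{main}
Let $\xi\in E$ lie outside a certain countable union of hyperplanes. Then for every $f\in\cH$,
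\begin{equation}\label{PF}
f(e)=\sum_{I\subset S}\ \sum_{x,C}\ \int_{\Gamma_{L,I}}\CT\left[\frac{p\;\omega_x\;\Theta^\ve_{x,\Psi(L,\eta)}(f)}{\prod_{\alpha\in S\setminus I}(a_\alpha+\ve_\alpha)}\big(\lambda+v(\ve)\big)\right]d\lambda .
\end{equation}
The inner sum runs over the charts $x$ and the components $C$ lying over a subspace $L$ for which $(L,I)$ is active. For each $f$ only finitely many terms are nonzero, and each of them converges absolutely.
\end{theorem}

\begin{remark}
The point $\xi$ can be taken arbitrarily close to $0$. The contours with $I=\emptyset$ are then the tempered ones, and $\xi$ prescribes how they pass the poles. If $I=\emptyset$ and no $a_\alpha$ vanishes identically on $L$, the integrand is simply $p\,\omega_x\Theta(f)/a_S$. The terms with $I\ne\emptyset$ are the residual series. The constant term differs from the value at $\ve=0$ only if $L_I$ lies in a pole of $\omega_x$ or in a hyperplane $a_\alpha=0$ with $\alpha\notin I$. It is then a finite combination of derivatives of standard supercharacters and pseudo-characters.

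An arbitrary $f\in C_c^\infty(\cG)$ is the sum of its $K\times K$-isotypic components. So \eqref{PF} also computes $f(e)$ for such $f$, if the sum over $K$-types is performed last.
\end{remark}

\subsection{Proof of the formula}

Let $\ve\in\mC^S$ and $r=\re\ve$, with all $r_\alpha>-1$. Repeat the definitions of $L_I$, $c$, $s_\alpha$, $\eta$ and activity with the equations $a_\alpha+r_\alpha=0$ in place of $a_\alpha=0$. The point $c$ is then displaced by $v(r)$. For $\Phi\in\cF$ and generic $(\xi,r)$ put
\begin{equation}\label{Peps}
\sP^{\xi,\ve}(\Phi)=\sum_{(L,I)\text{ active}}\ \int_{\Gamma_{L,I}+v(\ve)}\frac{m_L^\eta(\Phi)}{\prod_{\alpha\notin I}(a_\alpha+\ve_\alpha)}\,d\lambda .
\end{equation}

\begin{lemma}\label{finite}
Fix $\Phi$ and a bounded set of points $\xi$. There is a finite set of pairs $(L,I)$, independent of $\xi$ and $\ve$, outside which all terms of \eqref{Peps} vanish. If all $r_\alpha$ are large, only terms with $I=\emptyset$ occur.
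\end{lemma}
\begin{proof}
Let $(L,I)$ be active with $m^\eta_L(\Phi)\neq0$. The vector $c-\eta$ is orthogonal to $L$ and dominant for $\Psi(L,\eta)$. So (C2) gives $\langle c,c-\eta\rangle\le C_1|c-\eta|$. On the other hand
\[
\langle c,\eta\rangle=\langle c,\xi\rangle-\sum_{\alpha\in I}s_\alpha r_\alpha\le\langle c,\xi\rangle+\sum_{\alpha\in I}s_\alpha .
\]
The vectors $c-\xi$ and $\sum s_\alpha\alpha^\sharp$ have the same projection on $E_x$. By linear independence, $|s|\le C_2(1+|c|)$. Adding the two inequalities gives $|c|^2\le C_3(1+|c|)$, with constants independent of $L$, $\xi$ and $\ve$. So $c$ is bounded. This proves the first statement. The second follows because $a_\alpha(c)=-r_\alpha$ for $\alpha\in I$.
\end{proof}

\begin{lemma}\label{continue}
For all generic $(\xi,r)$, all $\Phi\in\cF$ and all $\alpha\in S$,
\begin{equation}\label{two}
\sP^{\xi,\ve}\big((\tau_\alpha-1)\Phi\big)=0,\qquad
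\sP^{\xi,\ve}\Big(\prod_{\beta\in S}(a_\beta+\ve_\beta)\,\Phi\Big)=\sP(\Phi).
\end{equation}
\end{lemma}

\begin{proof}
First let all $r_\beta$ be large. Then only $I=\emptyset$ occurs, and the second identity is immediate. Moreover $\re(a_\beta+\ve_\beta)>0$ on all contours that contribute. By Lemma \ref{mult},
\[
\sP^{\xi,\ve}(\Phi)=\int_{\mR_+^S}e^{-\sum t_\beta\ve_\beta}\,\sP\big(e^{-\sum t_\beta a_\beta}\Phi\big)\,dt .
\]
The first identity follows, because $\tau_\alpha$ commutes with every $a_\beta$ and preserves $\sP$.

We now vary $(\xi,r)$. For a fixed pair $(L,I)$, the quantities
\[
\eta,\qquad s_\alpha\quad(\alpha\in I),\qquad b_\alpha=a_\alpha(c)+r_\alpha\quad(\alpha\notin I)
\]
are affine coordinates on the space of all $(\xi,r)$. By Cauchy's theorem, the term $(L,I)$ is locally independent of $\xi$ and holomorphic in $\ve$, except where some $s_\alpha$ or $b_\alpha$ vanishes or $\eta$ lies on a wall. By Lemma \ref{finite}, the relevant hyperplanes form a locally finite arrangement. At a generic point of one of them, each term undergoes at most one of these events. We show that the resulting changes cancel. We take $\operatorname{Im}\ve$ generic, so that factors of the integrand which are constant on the contour remain holomorphic in $\ve$ and cause no change.

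\emph{The events $b_\alpha=0$ and $s_\alpha=0$.} Let $\alpha\notin I$, and suppose that $a_\alpha$ has gradient $g\ne0$ on $L_I$. The nearest points for $(L,I\cup\{\alpha\})$ and $(L,I)$ differ by $s_\alpha g$, where $s_\alpha$ belongs to the first pair. Hence $b_\alpha=-s_\alpha|g|^2$, where $b_\alpha$ belongs to the second. On the hyperplane $b_\alpha=0$ the two pairs have the same $c$, the same $\eta$ and the same remaining multipliers. As $b_\alpha$ becomes negative, the term $(L,I)$, if active, loses the residue at $a_\alpha+\ve_\alpha=0$. At the same moment $(L,I\cup\{\alpha\})$ becomes active. With our normalisation of measures its term is exactly that residue.

\emph{The event $\eta\in Z$, for a wall $Z$.} This affects a term only if its subspace is contained in $Z$, in which case the chamber $\Psi$ changes, or is perpendicular to $Z$, in which case the contour may cross a pole of $\omega_x$. Such terms come in pairs $(L,I)$ and $(L',I)$, with $L\subset Z$ and $L'$ as in \eqref{jump}. Denote the data of the second pair by primes. Let $g\ne0$ be the gradient of $\ell$ on $L'_I$.

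The projection of $\eta$ on $L'_I$ is $c'$, and its projection on $L$ is $c$. Hence $c'-c=\ell(\eta)g$, and
\[
\ell(\eta')=\ell(c')=\ell(\eta)\,|g|^2 .
\]
So $\eta$ and $\eta'$ cross $Z$ together and in the same direction. At the crossing $c=c'$ and $s=s'$, so the two pairs are both active or both inactive. If they are active, the total change is
\[
\int_{\Gamma_{L,I}+v(\ve)}\frac{\partial^\eta_{Z,L}(\Phi)}{\prod_{\alpha\notin I}(a_\alpha+\ve_\alpha)}\,d\lambda .
\]
Here we used that the volume in the measure of $\Gamma_{L,I}$ is $|g|$ times the volume in the measure of $\Gamma_{L',I}$. This change is zero by Theorem \ref{thP}.

Thus the functions of $\ve$ defined by \eqref{Peps} in adjacent regions are analytic continuations of one another. The identities \eqref{two} therefore spread from large $r$ to all regions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{sigmaeps}, and because $p$ commutes with $\tau_\alpha$ for $\alpha\in S$,
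\[
p\,\Theta^\ve(f)\equiv\prod_{\alpha\in S}(a_\alpha+\ve_\alpha)\;p\,\Theta^S(f)\quad\text{modulo }\sum_{\alpha\in S}(\tau_\alpha-1)\cF .
\]
Lemma \ref{continue} and Theorem \ref{limit} give
\begin{equation}\label{beforeCT}
\sP^{\xi,\ve}\big(p\,\Theta^\ve(f)\big)=f(e).
\end{equation}

We require of $\xi$ that, at $r=0$ and for every pair $(L,I)$, the following hold: the $s_\alpha$ are nonzero, $\eta$ lies on no wall containing $L$, and $c$ lies on no wall or hyperplane $a_\alpha=0$ which does not contain $L_I$. We also require that $(\xi,r)$ is generic for almost all $r$. These conditions exclude countably many hyperplanes.

For small $\ve$, the finitely many pairs of Lemma \ref{finite} then have the same activity and the same chamber as at $\ve=0$. The only factors of an integrand which are singular near $\ve=0$ are constant on $\Gamma_{L,I}$, and their poles are linear forms in $\ve$. After multiplication by these forms the integrand is holomorphic in $\ve$ and uniformly rapidly decreasing. So $\CT$ commutes with the integrals. Applying it to \eqref{beforeCT} gives \eqref{PF}.
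\end{proof}

The density on the typical spectrum can be stated without reference to $S$, $p$ or $\xi$.

\begin{corollary}\label{typical}
If $z\in Z(\fg)$ and $\pi_1$ divides $z(\lambda)$, then
\[
(zf)(e)=\sum_{x,C}\int_{\Gamma_L(0)}z(\lambda)\,\Theta_{x,\Psi(L,0)}(\chi)(f)\;\frac{\prod_{\gamma\in\Delta_0^+}(\lambda,\gamma)}{\prod_{\beta\in\Delta_1^+}(\lambda,\beta)}\;\omega_x(\chi)\,d\lambda ,
\]
where components on which $\pi_0$ vanishes are omitted.
\end{corollary}
\begin{proof}
Use \eqref{lim2} and let $\xi\to0$. The factor $\pi_0$ removes the poles on $\Gamma_L(0)$.
\end{proof}

\subsection{Decomposition into eigenfunctionals}

An individual pseudo-character is not invariant. We now show that the terms of \eqref{PF} combine into invariant eigenfunctionals. For $J\subset S$ let $E_J$ be the common kernel of the $a_\alpha$, $\alpha\in J$, and let $\varpi:E\to E/\mR J$ be the projection. Every point $\kappa\in\varpi(E_J)_\mC$ defines a character of $Z(\fg)$.

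\begin{theorem}\label{spectral}
For each $J\subset S$ there are countably many vertical contours $\Gamma\subset\varpi(E_J)_\mC$ and linear functionals $\Xi_{\Gamma,\kappa}$ on $\cH$, $\kappa\in\Gamma$, with the following properties.
\begin{enumerate}
\item Each $\Xi_{\Gamma,\kappa}$ is invariant under $\ad\fg$, and does not depend on the choice of \eqref{split}.
\item Each $\Xi_{\Gamma,\kappa}$ is annihilated by a fixed power of $z-z(\kappa)$, for every $z\in Z(\fg)$.
\item For $f\in\cH$ we have $f(e)=\sum_J\sum_\Gamma\int_\Gamma\Xi_{\Gamma,\kappa}(f)\,d\kappa$, with finitely many nonzero terms.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\mu_J(\Phi)=\CT\big[\ve^J\,\sP^{\xi,\ve}(p\Phi)\big]$. Then $f(e)=\sum_J\mu_J(\Theta^J(f))$, and $\mu_J$ vanishes on $(\tau_\alpha-1)\cF$ for $\alpha\in S$. The variable $\ve_\alpha$ occurs in a singular factor of the term $(L,I)$ only if $a_\alpha$ vanishes on $L_I$. Hence only subspaces $L_I\subset E_J$ contribute to $\mu_J$. Each contribution is an integral of derivatives of $\Phi$ against meromorphic coefficients.

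Consider the countably many subspaces $F\subset E_J$ obtained by intersecting these $L_I$ with walls and with hyperplanes $a_\alpha=0$. In each image $M=\varpi(F)$ choose a point $c_M$ lying in no smaller image. Let $\Gamma_M$ be the vertical contour in $M_\mC$ through $c_M$. Move each contour in $F_\mC$ until it lies over $\Gamma_{\varpi(F)}$. This produces finitely many terms of the same kind on smaller subspaces, which we move in turn. Then integrate by parts along $F$, so that the directions of all derivatives project into a fixed complement of the tangent space of $M$. The orders of the derivatives are bounded in terms of $\fg$. Fubini's theorem gives
\[
\mu_J(\Phi)=\sum_M\int_{\Gamma_M}\mu_{M,\kappa}(\Phi)\,d\kappa ,
\]
where $\mu_{M,\kappa}(\Phi)$ depends only on a jet of bounded order of $\Phi$ along $\varpi^{-1}(\kappa)$. Define $\Xi_{\Gamma_M,\kappa}(f)=\mu_{M,\kappa}(\Theta^J(f))$. This gives (3).

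Let $\Phi\in(\tau_\alpha-1)\cF$ with $\alpha\in J$, and let $\psi\in\cE$ factor through $\varpi$. Then $\mu_J(\psi\Phi)=0$. This number is a finite sum of integrals over the $\Gamma_M$ of normal derivatives of $\psi$, and the coefficient of $\psi$ itself is $\mu_{M,\kappa}(\Phi)$. All the coefficients must vanish. Otherwise choose a maximal $M$ carrying a nonzero coefficient, and a nonzero coefficient of highest order on it. Take for $\psi$ the product of an exponential, the corresponding monomial in the normal coordinates, and a polynomial which is nonzero on $M$ and vanishes to high order on the other contributing subspaces. Injectivity of the Fourier transform gives a contradiction. So $\mu_{M,\kappa}$ vanishes on $n[f]$ for all $n\in\cM_J$, and (1) follows from Lemma \ref{divide}.

For (2), suppose $z(\kappa)=0$ and put $u=z(\lambda)^N$. Let $\mathfrak i$ be the ideal of $\varpi^{-1}(\kappa)$. For $I\subset J$ the iterated difference $\prod_{\alpha\in I}(\tau_\alpha-1)u$ lies in $\mathfrak i^N$, and it vanishes on each hyperplane $a_\alpha=0$, $\alpha\in I$. It therefore equals $a_Iu_I$ with $u_I\in\mathfrak i^{N-k}$. Regroup \eqref{split} as $\sigma=\sum_{I\subset J}n_I\,a_{J\setminus I}\nabla_I$. Summation by parts gives
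\[
\sigma z^N=\sigma u\equiv\Big(\sum_{I\subset J}(-1)^{|I|}\,n_I\,e^{\sum_{\alpha\in I}\alpha}\,u_I\Big)a_J\qquad\text{modulo }\cM_J .
\]
Cancelling $a_J$ as in Lemma \ref{divide}, we get $\sigma^Jz^N\in\cM\mathfrak i^{N-k}+\cM_J$. Hence $\Xi_{\Gamma_M,\kappa}(z^Nf)=0$ once $N-k$ exceeds the order of the jets.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
For the classical series, choose coordinates $l_i,l'_j$ on $E$ in which the isotropic roots give the linear forms $l_i-l'_j$, and for $\mathfrak{osp}$ also $l_i+l'_j$. Let $S$ correspond to $l_i-l'_i$, $i\le k$. Expand $\pi_0/\pi_1$ by Cauchy's determinant, in the variables $l_i,l'_j$ for $\mathfrak{gl}$ and in their squares for $\mathfrak{osp}$. This shows that, up to a constant, $p$ can be taken to be the ratio $\pi_0/\pi_1$ for the roots involving only coordinates of index greater than $k$. Thus for all real forms of $GL(m|n)$ with $m\ge n$,
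\[
p\ \propto\prod_{n<i<j\le m}(l_i-l_j).
\]
For $OSp(2m|2n)$ we get $\prod_{n<i<j\le m}(l_i^2-l_j^2)$ if $m\ge n$, and
\[
p\ \propto\prod_{m<i<j\le n}(l_i'^2-l_j'^2)\prod_{m<j\le n}l'_j\qquad\text{if }m<n.
\]
\end{example}

\begin{example}
Suppose the defect is one. This covers $U(p,q|1)$, $OSp(m|2)$ for $m\geq2$, $OSp(2|2n)$, $OSp(3|2n)$ and the exceptional supergroups. Write $S=\{\alpha\}$, $a=a_\alpha$ and $\Theta^\ve=\Theta+\ve\Theta^S$. Omitting the indices $x$ and $\Psi$, formula \eqref{PF} becomes
\[
f(e)=\sum_{a|_L\ne0}\int_{\Gamma_L(\xi)}\frac{p\,\omega}{a}\,\Theta(f)
+\sum_{a|_L=0}\int_{\Gamma_L(\xi)}p\,\omega\,\Theta^S(f)
+{\sum}'\int_{\Gamma_{L,S}}\mathcal R(f).
\]
The last sum runs over the components on which $a$ is not constant and $\re a<0$ on $\Gamma_L(\xi)$. If $\omega$ is regular along $a=0$, then $\mathcal R(f)=p\,\omega\,\Theta(f)$. Otherwise $\omega=\tilde\omega/a$ with $\tilde\omega$ regular there, and
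\[
\mathcal R(f)=\partial_a\big(p\,\tilde\omega\,\Theta(f)\big)-p\,\tilde\omega\,\Theta^S(f).
\]
Here $\partial_a$ is the derivative in $L$ normal to $a=0$, scaled so that $\partial_aa=1$.
\end{example}

\begin{example}
Take $\fg=\mathfrak{gl}(1|1)$ and $\cG_0=U(1)\times\mR_{>0}$. Then $\chi=(n,\nu)\in\mZ\times\mC$, $\alpha=(1,-1)$ and $a=n+\nu$. The tempered contour is $\re\nu=-\frac12$, so the residual points are $(n,-n)$ with $n\le0$. At these points $\Theta=(\tau_\alpha-1)\Phi_1$, in the notation of Section \ref{outline}. The residual sum telescopes, and
\[
f(e)=\sum_{n\in\mZ}\frac1{2\pi i}\int_{\re\nu=-1/2}\frac{\Theta(n,\nu)(f)}{n+\nu}\,d\nu\;+\;\Phi_1(1,-1).
\]
The last term is a multiple of $\int_\cG f$. So the trivial representation occurs discretely on this noncompact supergroup, like the constant mode found by Zirnbauer \cite{Zi}.
\end{example}

\section{Conclusion}

Theorem \ref{main} expresses $f(e)$ through explicit contour integrals, for every linear real form of the underlying group and with no restriction on the central character. Its ingredients are Harish-Chandra's trigonometric factors, the polynomial $p$, and the standard supercharacters and pseudo-characters supplied by Theorem \ref{thtransfer}. Theorem \ref{spectral} turns this expression into a spectral decomposition for the centre of the enveloping algebra.

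Some questions remain open. For $\fg$ of type II and atypical $\lambda$, we have shown that $\Theta(\chi)$ is an invariant eigendistribution, but we have not identified it with the supercharacter of a cohomologically induced module. The functionals of Theorem \ref{spectral} are constructed on $K$-finite functions, and we have not proved that they extend continuously to $C_c^\infty(\cG)$. Finally, $\mathfrak{sl}(n|n)$, $\mathfrak{psl}(n|n)$, $D(2,1;a)$ with non-real $a$, the strange series and nonlinear covering groups are not treated.

\end{document}
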